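\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{thm}[lm]{Theorem}
\newtheorem{prop}[lm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lm]{Definition}
\newtheorem{rmk}[lm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ti}{\mathrm i}
\newcommand{\ee}{\mathfrak e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\bal}{\boldsymbol\alpha}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Tracy--Widom Statistics for the $\times2\times3$ Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

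\begin{abstract}
We study the matrix with entries $\exp(2\pi\ti\,2^m3^nx)$, which is read off a single orbit of a zero-entropy action and uses only linearly many digits of the uniform random number $x$. We prove that its largest singular values have the Tracy--Widom fluctuations of a complex Gaussian matrix.
\end{abstract}

\maketitle

\section{Introduction}

The Tracy--Widom law \cite{TW} was discovered for the largest eigenvalue of a Gaussian matrix. It is now known to govern the spectral edge of Wigner matrices \cite{EYY,So1,TV}, of sample covariance matrices \cite{KY,So2}, and of matrices whose entries have decaying correlations \cite{AC,AEKS}. In all of these ensembles, the amount of randomness grows in proportion to the number of entries. It is natural to ask how much of it is needed.

Adhikari, Lemm and Yau \cite{ALY} gave this question a dynamical form. They asked whether a matrix obtained by sampling a function along the orbits of an ergodic system has random matrix statistics. For the skew-shift, which has zero entropy, they proved the global semicircle law and left the finer scales open; see also \cite{CL}. Adhikari and Lemm \cite{AL1} reached the scale $N^{-\theta}$, for a small $\theta>0$, with polynomial phases of high degree and independent rows. In \cite{AL2} they established bulk universality for a matrix filled along an orbit of the doubling map. That system has positive entropy, and an $N\times N$ matrix consumes on the order of $N^2$ independent digits of the starting point.

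These works leave open whether a system of \textit{zero entropy} can produce random matrix statistics on the scale of individual eigenvalues. We are not aware of any earlier example, either in the bulk or at the edge. In this paper we settle the question at the edge.

Our example is Furstenberg's $\times2\times3$ action on the circle \cite{Fu}. Each of the two maps is chaotic, but their joint action has zero entropy. Its orbits are indexed by pairs of integers, so that an orbit is already a matrix,
\[
X_{mn}=\exp(2\pi\ti\,2^m3^nx).
\]
The first $O(N)$ binary digits of $x$ determine the $N\times N$ block of this array up to an exponentially small error. Linear statistics of the array are well understood: there are moment inequalities \cite{GV}, a law of the iterated logarithm \cite{Ph} and a central limit theorem \cite{FP}; see the survey \cite{FQQ}. We know of no previous determination of its operator norm, even to leading order. Norm bounds are available for pseudo-random matrices whose entries are $k$-wise independent with growing $k$ \cite{LS,ST}, but the entries of $X$ are not even pairwise independent.

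The \textit{main result} reads informally as follows.

\medskip
\textit{The largest singular values of the $\times2\times3$ matrix obey the Tracy--Widom law.}
\medskip

The entry $X_{11}$ determines the whole matrix. More seriously, there are too few digits for any approximation with a short range of dependence, since each new digit of $x$ has to serve about $N$ new entries. We show that these entries nevertheless have almost the moments of independent variables. This is a statement about approximate linear relations among the numbers $2^m3^n$. We do not rule out such relations. We show, by o-minimal point counting, that they come in few shapes, and this is enough for a comparison with the Gaussian ensemble.

The paper is organized as follows.
\begin{itemize}
\item In Section \ref{sec:model}, we introduce the ensemble and state the results.
\item In Section \ref{sec:resample}, we cut the matrix into frequency shells and compute their moments by resampling digits.
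\item In Section \ref{sec:arith}, we prove the arithmetic input.
\item In Section \ref{sec:chains}, we estimate products of resolvents.
\item In Section \ref{sec:compare}, we compare with the Gaussian ensemble, assuming weak a priori bounds.
\item In Section \ref{sec:local}, we obtain these bounds by induction on the spectral scale.
\item In Section \ref{sec:proofs}, we deduce the main results. Facts about the Gaussian ensemble are collected in Appendix \ref{app:gauss}.
\end{itemize}

\section{Model and main result}\label{sec:model}

\subsection{The $\times p\times q$ matrix}
Fix multiplicatively independent integers $p,q\ge2$, for example $p=2$ and $q=3$. Let $M=M(N)\le N$ be such that $M/N$ has a positive limit. We consider the $M\times N$ matrix
\begin{equation}\label{eq:X}
X=\bigl(\exp(2\pi\ti\,p^mq^nx)\bigr)_{1\le m\le M,\ 1\le n\le N},
\end{equation}
where $x$ is uniformly distributed in $[0,1)$. Its singular values are denoted by $\sigma_1\ge\sigma_2\ge\dots\ge\sigma_M$. Matrices with more rows than columns are covered by exchanging $p$ and $q$.

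\subsection{First result: location of the edge}

\begin{thm}[Norm bound]\label{thm:norm}
For all $\eps,D>0$ and all sufficiently large $N$,
\[
\P\bigl(\sigma_1>\sqrt M+\sqrt N+N^{-1/6+\eps}\bigr)\le N^{-D}.
\]
\end{thm}

By the Borel--Cantelli lemma, this is a statement about almost every individual number $x$. For such $x$, for all large $N$, and simultaneously for all $a,b\in\C^N$,
\[
\Bigl|\sum_{m,n=1}^Na_mb_n\exp(2\pi\ti\,2^m3^nx)\Bigr|\le\bigl(2\sqrt N+N^{-1/6+\eps}\bigr)\|a\|_2\|b\|_2 .
\]

\subsection{Main result --- Edge universality}
Let $\mathfrak a_1>\mathfrak a_2>\dots$ be the points of the Airy point process with $\beta=2$. The distribution function of $\mathfrak a_1$ is the Tracy--Widom function $F_2$.

\begin{thm}[Main result --- Edge universality]\label{thm:main}
For every $k\ge1$, as $N\to\infty$,
\[
\left(\frac{2\,(\sigma_i-\sqrt M-\sqrt N)}{(M^{-1/2}+N^{-1/2})^{1/3}}\right)_{1\le i\le k}\longrightarrow(\mathfrak a_1,\dots,\mathfrak a_k)
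\]
in distribution. In particular, if $M=N$, then for every $s\in\R$,
\[
\P\bigl(\sigma_1\le2\sqrt N+2^{-2/3}N^{-1/6}s\bigr)\longrightarrow F_2(s).
\]
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item Theorem \ref{thm:main} shows that the constant and the exponent in Theorem \ref{thm:norm} are optimal.
\item The entries have non-vanishing mixed third moments. For $(p,q)=(2,3)$, examples come from $1+1=2$, $1+2=3$ and $1+8=9$. The proof allows for all of these.
\item The argument in Section \ref{sec:arith} does not give an explicit threshold for $N$.
\end{enumerate}
\end{rmk}

\begin{rmk}[Open problem]
We do not prove universality in the bulk. There, on the scale of the level spacing, our expansions have no small parameter. It would be interesting to obtain the sine process for \eqref{eq:X}.
\end{rmk}

\subsection{Delocalization of singular vectors}

\begin{thm}[Delocalization at the edge]\label{thm:deloc}
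Let $\eps,D>0$ and let $N$ be sufficiently large. With probability at least $1-N^{-D}$, every left or right unit singular vector $u$ of $X$ with singular value at least $\sqrt M+\sqrt N-N^{-1/6}\log N$ satisfies $\|u\|_\infty^2\le N^{-1+\eps}$.
\end{thm}

\subsection{Proof strategy}
The framework is Lindeberg's replacement method \cite{Ch,TV} in the form of a Green's function comparison \cite{EYY}. We replace the entries by Gaussians in shells, starting from the highest frequencies $p^mq^n$.
\begin{itemize}
\item We resample the binary digits of $x$ beyond a cutoff, a device used for the doubling map in \cite{AL2}. This leaves the lower frequencies essentially unchanged. It averages out every monomial in the higher frequencies, unless these satisfy an approximate linear relation.
\item Habegger's version \cite{Ha} of the Pila--Wilkie theorem \cite{PW}, together with a determinant argument, shows that approximate relations have only $N^\eps$ possible shapes.
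\item The frequencies have no gap in which the cutoff could be placed. We create gaps by a telescoping identity, in the spirit of the nested expansions in \cite{EKS,Ti}.
\item At the edge, the only dangerous terms come from relations among three entries that form a corner. The inequality $1/p+1/q<1$ excludes exactly these.
\item The a priori bounds follow from the comparison itself by induction on the spectral scale, as in \cite{KY}.
\end{itemize}

Throughout, $N$ is large, and constants $C$ may depend on $p$, $q$, $\lim M/N$ and on parameters that are declared fixed. A quantity is \textit{negligible} if it is $O(N^{-D})$ for every $D$. An event holds \textit{with overwhelming probability} if its complement has negligible probability. We write $Y\prec Z$ if, for each $\eps>0$, we have $|Y|\le N^\eps Z$ with overwhelming probability, uniformly in all parameters that are not fixed.

\section{Step I: Resampling along frequency shells}\label{sec:resample}

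\subsection{Shells and backgrounds}
Let $\Xi$ be an $M\times N$ matrix of independent standard complex Gaussians, independent of $x$, and set
\[
H=\frac1{\sqrt N}\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad
\tilde H=\frac1{\sqrt N}\begin{pmatrix}0&\Xi\\\Xi^*&0\end{pmatrix}.
\]
These matrices are indexed by the disjoint union of the rows and the columns of $X$. An \textit{entry} is a position $e\in\{1,\dots,M\}\times\{1,\dots,N\}\subset\Z^2$. We also regard it as the pair of indices formed by its row and its column. The \textit{frequency} of $e=(u,v)$ is $s(e)=p^uq^v$.

Let $L=4\lceil\log N\rceil^2$, so that $2^{-cL}$ is negligible for every $c>0$. For $h\in\Z$, the $h$-th \textit{shell} consists of the entries with
\[
2^{hL}\le s(e)<2^{(h+1)L}.
\]
It is empty unless $0\le h<N$, and it has at most $L$ entries in each row and in each column. Let $W_h$ and $\tilde W_h$ be the Hermitian matrices obtained from $H$ and $\tilde H$ by keeping only the $h$-th shell. Then
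\begin{equation}\label{eq:shellnorm}
\|W_h\|+\|\tilde W_h\|\prec N^{-1/2}.
\end{equation}

\begin{defn}[Backgrounds and fresh perturbations]
For integers $i\le j+1$, the matrix
\[
B_{i,j}=\sum_{h<i}W_h+\sum_{h>j}\tilde W_h
\]
is called a \textit{background of width} $j-i+1$. A \textit{fresh perturbation} of $B_{i,j}$ is a matrix $V=\sum_{h=i}^jV_h$, where each $V_h$ is chosen from the three options $0,W_h,\tilde W_h$, and the option $W_i$ is not used. Its \textit{support} is the union of the shells for which the option $0$ is not used.
\end{defn}

The backgrounds $H^{(j)}=B_{j,j-1}$ of width zero interpolate between $H^{(0)}=\tilde H$ and $H^{(N)}=H$.

A \textit{signed entry} is a pair $\alpha=(e,\varsigma)$ with $\varsigma=\pm1$. Let $A_\alpha$ be the matrix unit at (row of $e$, column of $e$) if $\varsigma=1$, and its transpose if $\varsigma=-1$. A fresh perturbation can be written as
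\[
V=N^{-1/2}\sum_\alpha\xi_\alpha A_\alpha,
\]
where $\alpha$ runs over the signed entries of the support. Here $\xi_\alpha$ is $\exp(2\pi\ti\,\varsigma s(e)x)$, or else $\Xi_e$ or $\overline{\Xi_e}$.

\subsection{Near-relations}
Three signed entries form a \textit{corner} if one of them has the sign opposite to that of the other two, and shares its column with one of these and its row with the other.

\begin{defn}[Admissible tuples]\label{def:adm}
Let $\cP\subset\Z^2$ satisfy $0\in\cP=-\cP$. A tuple $\bal=(\alpha_1,\dots,\alpha_n)$ of signed entries $\alpha_t=(e_t,\varsigma_t)$ is \textit{admissible} if it can be partitioned into sets, called \textit{relations}, with the following properties.
\begin{enumerate}[label=(R\arabic*)]
\item Each relation has at least two members, and $e_t-e_{t'}\in\cP$ for any two of them.
\item A relation of size two consists of the same entry with both signs.
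\item A relation of size three is not a corner.
\end{enumerate}
The tuple is \textit{simple} if it consists of $n/2$ distinct entries, each taken once with each sign.
\end{defn}

\begin{prop}[Structure of near-relations]\label{prop:near}
Fix $k\ge1$ and $\eps>0$. For large $N$ there is a set $\cP$ as above with $|\cP|\le N^\eps$ such that every tuple of $n\le k$ signed entries satisfying
\begin{equation}\label{eq:near}
\Bigl|\sum_{t=1}^n\varsigma_ts(e_t)\Bigr|\le2^{-L/2}\min_ts(e_t)
\end{equation}
is admissible.
\end{prop}

This is proved in Section \ref{sec:arith}. From now on, admissibility refers to such a set $\cP$.

\subsection{Resampling binary digits}

\begin{lm}[Moments of fresh perturbations]\label{lm:resample}
Fix $k$. Let $V$ be a fresh perturbation of $B=B_{i,j}$, and let $\bal$ be a tuple of $n\le k$ signed entries of its support. There is a random variable $\mu_{\bal}$ such that
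\begin{enumerate}[label=(\roman*)]
\item $|\mu_{\bal}|\le k!$ always, $\mu_{\bal}=1$ if $\bal$ is simple, and $|\mu_{\bal}|\le k!\,2^{-L/4}$ if $\bal$ is not admissible;
\item if $\Phi$ is a function of a Hermitian matrix whose supremum norm and Lipschitz constant are at most $N^C$, then
$\E[\Phi(B)\xi_{\alpha_1}\cdots\xi_{\alpha_n}]-\E[\Phi(B)\mu_{\bal}]$
is negligible.
\end{enumerate}
\end{lm}

\begin{proof}
Put $P=(i+\frac14)L$ if $i\ge0$ and $P=0$ otherwise. Let $x'$ have the same first $P$ binary digits as $x$, followed by new independent fair digits. Then $x'$ is uniformly distributed. All frequencies that occur in $B$ are smaller than $2^{iL}$, so $\|B(x)-B(x')\|\le CN2^{-L/4}$.

In the expectation in (ii), we first replace $x$ by $x'$ everywhere, which changes nothing. We then replace $B(x')$ by $B(x)$, which causes a negligible error. This proves (ii) with $\mu_{\bal}$ defined as the conditional expectation of the monomial at $x'$, given $x$ and the Gaussian variables in $B$.

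Now $\mu_{\bal}$ is a product of two factors. The first is the expectation of the Gaussian part of the monomial. It is at most $k!$, and it vanishes unless this part splits into pairs as in (R2). The second is the average of $\exp(2\pi\ti rx')$ over a dyadic interval of length $2^{-P}$, where $r=\sum\varsigma_ts(e_t)$ is the sum over the remaining members. Both factors equal $1$ if $\bal$ is simple.

Suppose that the remaining members violate \eqref{eq:near}. Their frequencies are at least $2^{(i+1)L}$, because $W_i$ is not used, and hence $|r|>2^{(i+1/2)L}$. For $i\ge0$ the average is at most $2^P/|r|\le2^{-L/4}$. For $i<0$ it is zero. If instead they satisfy \eqref{eq:near}, or if there are none, and if the first factor is non-zero, then $\bal$ is admissible by Proposition \ref{prop:near}.
\end{proof}

\section{Counting near-relations}\label{sec:arith}

In this section we prove Proposition \ref{prop:near}. For $f=(u,v)\in\R^2$ put $\omega(f)=u\log p+v\log q$, so that $s(e)=\exp\omega(e)$. We use the maximum norm on $\R^d$.

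\subsection{Preliminaries}
By Baker's theorem \cite[Theorem 3.1]{Ba}, there is $\kappa=\kappa(p,q)$ such that
\begin{equation}\label{eq:baker}
|\omega(f)|\ge(2+|f|)^{-\kappa},\qquad f\in\Z^2\setminus\{0\}.
\end{equation}
We also use the following special case of \cite[Theorem 6]{Ha}. The structure $\R_{\mathrm{an}}$ of restricted analytic functions is o-minimal and polynomially bounded \cite{vdD}, as that theorem requires.

\begin{thm}[Habegger]\label{thm:hab}
Let $Y\subset\R^d$ be closed and definable in $\R_{\mathrm{an}}$, and let $\eps>0$. There are $c\ge1$ and $\beta\in(0,1]$ with the following property. For all $A\ge1/\beta$ and $T\ge1$, there is a collection of at most $cT^\eps$ sets $\mathcal D\subset Y$ such that
\begin{enumerate}[label=(\roman*)]
\item each $\mathcal D$ is a connected open subset of the non-singular locus of a real algebraic set of dimension $\dim\mathcal D$;
\item if $w\in Y$ and $f\in\Z^d$ satisfy $|f|\le T$ and $|w-f|<c^{-1}T^{-A}$, then $w$ has distance less than $T^{-\beta A}$ from one of the sets $\mathcal D$.
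\end{enumerate}
\end{thm}

Finally, we need a classical fact. Let $g_1,\dots,g_r$ be analytic algebraic functions on an interval, with non-constant pairwise differences. Then
\begin{equation}\label{eq:indep}
\exp g_1,\dots,\exp g_r\text{ are linearly independent over the algebraic functions.}
\end{equation}
Indeed, take a shortest relation and divide by its first term to get $1+\sum_{t\ge2}a_t\exp(g_t-g_1)=0$. Differentiation gives a shorter relation, which must be trivial. So $a_2\exp(g_2-g_1)$ is constant. This is impossible, because the exponential of a non-constant algebraic function is not algebraic.

\subsection{Relations with unit coefficients}

\begin{lm}\label{lm:unit}
Fix $r\ge2$, signs $\varsigma_1,\dots,\varsigma_r$, and $K\ge1$, $\eps>0$. There is $A$ such that for large $N$ there is a set $\cP_0\subset\Z^2$ with $|\cP_0|\le N^\eps$ and the following property. If $f_1,\dots,f_r\in\Z^2$ satisfy
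\[
|f_t|\le KN,\qquad|\omega(f_t)|\le K,\qquad\Bigl|\sum_t\varsigma_t\exp\omega(f_t)\Bigr|\le N^{-A},
\]
then $f_t-f_{t'}\in\cP_0$ for some $t\ne t'$.
\end{lm}

\begin{proof}
The set
\[
Y=\Bigl\{(w_1,\dots,w_r)\in(\R^2)^r:\ |\omega(w_t)|\le K+1\text{ for all }t,\ \ \sum_t\varsigma_t\exp\omega(w_t)=0\Bigr\}
\]
is closed and definable in $\R_{\mathrm{an}}$. Apply Theorem \ref{thm:hab} with $\eps/2$, with $T=KN$, and with an exponent $A'$ such that $\beta A'\ge\kappa+1$. Put $A=A'+1$. A tuple $f$ as in the statement can be moved into $Y$ by changing one coordinate of $f_1$ by $O(N^{-A})$. It therefore lies within $CN^{-\kappa-1}$ of one of at most $N^\eps$ sets $\mathcal D$.

We claim that for each $\mathcal D$ there are $t\ne t'$ such that $\omega(w_t-w_{t'})$ is constant on $\mathcal D$. Suppose not. Since $\mathcal D$ is a connected analytic manifold, there is a point at which none of these functions has vanishing differential. Near that point, $\mathcal D$ is parametrized by analytic algebraic functions. Along a generic line in the parameter space, the functions $g_t=\omega(w_t)$ are algebraic and have non-constant differences. As $\mathcal D\subset Y$, this contradicts \eqref{eq:indep}.

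Fix such a pair $t,t'$ for each $\mathcal D$. For tuples $f$ near $\mathcal D$, the number $\omega(f_t-f_{t'})$ is confined to an interval of length $CN^{-\kappa-1}$. By \eqref{eq:baker}, at most one vector $f_t-f_{t'}$ is possible. We let $\cP_0$ consist of these vectors.
\end{proof}

\subsection{Relations with arbitrary coefficients}
We need a bound that is uniform in the coefficients. We obtain it by eliminating them with a determinant.

\begin{lm}\label{lm:coeff}
Fix $n\ge2$ and $\eps>0$. There is $A$ such that the following holds for large $N$. For all non-zero real numbers $c_1,\dots,c_n$ there is a set $\cP_1\subset\Z^2$ with $|\cP_1|\le N^\eps$ such that, whenever entries $e_1,\dots,e_n$ satisfy
\begin{equation}\label{eq:coeff}
\Bigl|\sum_tc_ts(e_t)\Bigr|\le N^{-A}\max_t|c_ts(e_t)|,
\end{equation}
we have $e_t-e_{t'}\in\cP_1$ for some $t\neq t'$.
\end{lm}

\begin{proof}
Given a solution of \eqref{eq:coeff}, write $e_t=f_t+(h_t,0)$ with $h_t\in\Z$ and $0\le\omega(f_t)<\log p$. Then $|f_t|\le CN$. Choose $t_0$ to maximize $|c_t|p^{h_t}$, and set
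\[
y_t=\frac{c_t}{c_{t_0}}\,p^{h_t-h_{t_0}}\in[-1,1],\qquad I=\{t:|y_t|\ge N^{-A}\}.
\]
Then
\begin{equation}\label{eq:normalized}
\Bigl|\sum_{t\in I}y_t\exp\omega(f_t)\Bigr|\le CN^{-A}.
\end{equation}
Since $y_{t_0}=1$, we have $d:=|I|\ge2$. We sort the solutions into classes according to $t_0$, $I$ and $(h_t-h_{t_0})_{t\in I}$. There are $O((\log N)^n)$ classes, uniformly in the $c_t$. Within a class, the vector $y=(y_t)_{t\in I}$ is fixed.

In a given class, choose a maximal family $\mathcal F$ of solutions on which each of the maps $f_t-f_{t'}$, for distinct $t,t'\in I$, is injective. By maximality, every solution in the class shares one of these differences with a member of $\mathcal F$. It then also shares the corresponding difference $e_t-e_{t'}$. It is therefore enough to show that $|\mathcal F|\le CN^{\eps/2}$.

Take any $d$ members $f^{(i)}$, $i\in I$, of $\mathcal F$, with repetitions allowed. The matrix $(\exp\omega(f^{(i)}_t))_{i,t\in I}$ has bounded entries. By \eqref{eq:normalized}, it maps $y$ to a vector of size $O(N^{-A})$. Since $y_{t_0}=1$, Cramer's rule shows that its determinant is $O(N^{-A})$. In other words,
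\[
\Bigl|\sum_\pi\operatorname{sgn}(\pi)\exp\omega\Bigl(\sum_if^{(i)}_{\pi(i)}\Bigr)\Bigr|\le CN^{-A},
\]
where $\pi$ runs over the permutations of $I$. For $A$ large enough, Lemma \ref{lm:unit} applies with $r=d!$ and $\eps/2$. It gives $\pi\ne\pi'$ with
\[
\sum_i\bigl(f^{(i)}_{\pi(i)}-f^{(i)}_{\pi'(i)}\bigr)\in\cP_0.
\]
Given $\pi$ and $\pi'$, fix $i$ with $\pi(i)\ne\pi'(i)$. By injectivity, $f^{(i)}$ is determined by the other $d-1$ members and by the element of $\cP_0$. Counting $d$-tuples, we find $|\mathcal F|^d\le(d!)^2|\cP_0||\mathcal F|^{d-1}$, as required.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:near}]
Assume \eqref{eq:near}. Put $s_*=\min_ts(e_t)$, and let $r(S)=\sum_{t\in S}\varsigma_ts(e_t)$ for $S\subset\{1,\dots,n\}$. Consider the thresholds
\[
\tau_h=2^{-L/2}\,2^{hL/2^{k+2}}s_*,\qquad0\le h\le2^k.
\]
There are fewer than $2^k$ non-empty sets $S$, so some interval $(\tau_h,\tau_{h+1}]$ contains none of the numbers $|r(S)|$. Call $S$ \textit{null} if $|r(S)|\le\tau_h$. The full set is null. If $S'\subset S$ are null, then so is $S\setminus S'$, because $2\tau_h\le\tau_{h+1}$. Hence $\{1,\dots,n\}$ is a disjoint union of minimal non-empty null sets. These will be the relations.

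Let $S$ be one of them. Then $|r(S)|\le2^{-L/4}s_*$, so $|S|\ge2$. If $|S|=2$, the signs are opposite, and the entries coincide by \eqref{eq:baker}. This is (R2).

For a corner, we have $|r(S)|=s(e)\,|p^a+q^b-1|$ with $a,b\in\Z$, where $s(e)$, $p^as(e)$ and $q^bs(e)$ are the three frequencies. If $a\ge0$ or $b\ge0$, this is at least $s_*$. If both are negative, it is at least $(1-\frac12-\frac13)s_*$. So a corner is not null, which is (R3).

It remains to count the possible differences within $S$. By minimality, every non-empty proper subset $S'\subset S$ satisfies
\[
r(S')\ne0,\qquad|r(S)|\le2^{-L/2^{k+2}}|r(S')|.
\]
Fix the signs and start with the partition of $S$ into singletons. Suppose that $S$ has been divided into at least two groups and that the differences within each group have been specified. Choose a representative entry in each group. The sum over a group is $c\,s(e)$, where $e$ is its representative and $c\neq0$ is determined by the specified data. These sums satisfy \eqref{eq:coeff} for every fixed $A$. Lemma \ref{lm:coeff}, with $\eps/2k$ in place of $\eps$, gives two groups whose representatives differ by one of at most $N^{\eps/2k}$ vectors. This list of vectors depends only on the specified data. We specify the difference and merge the two groups.

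After fewer than $k$ steps, all differences within $S$ are specified. The procedure has at most $CN^{\eps/2}$ possible outcomes. Let $\cP$ consist of $0$ and of all differences that occur in them.
\end{proof}

\section{Step II: Resolvent estimates}\label{sec:chains}

\subsection{Basic bounds}
For a Hermitian matrix $B$ and $z=E+\ti\eta$ with $\eta>0$, let $G=G(B,z)=(B-z)^{-1}$. We use the Ward identity
\begin{equation}\label{eq:ward}
\sum_b|G_{ab}|^2=\sum_b|G_{ba}|^2=\frac{\im G_{aa}}\eta .
\end{equation}

\begin{defn}[Control parameters]
We set
\[
\Lambda(B,z)=\max_{a\ne b}|G_{ab}|+\max_a\im G_{aa},\qquad
R(B,z)=\bigl((B-E)^2+\eta^2\bigr)^{-1/2}.
\]
For any matrix $V$, we set $\theta(B,V,z)=\|R^{1/2}VR^{1/2}\|$, where $R=R(B,z)$.
\end{defn}

\begin{lm}\label{lm:basic}
Let $z=E+\ti\eta$ and $R=R(B,z)$.
\begin{enumerate}[label=(\alph*)]
\item If $\theta(B,V,z)\le\frac12$, then $(B+V-z)^{-1}=R^{1/2}YR^{1/2}$ with $\|Y\|\le2$, and likewise with $\bar z$ in place of $z$. In particular, these inverses have norm at most $2/\eta$. If $V$ is Hermitian, then $\im G(B+V,z)\le2R$.
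\item Let $z'=E+\ti y$ with $y\ge\eta$. Then
\begin{gather*}
R(B,z')\le R\le\frac y\eta R(B,z'),\qquad\theta(B,V,z')\le\theta(B,V,z)\le\frac y\eta\theta(B,V,z'),\\
\im G(B,z)\le\frac y\eta\im G(B,z'),\qquad|G(B,z)_{ab}-G(B,z')_{ab}|\le\frac y\eta\Lambda(B,z').
\end{gather*}
\item For $y_0>0$ we have $R\le5Q+y_0^{-1}$, where $Q$ is the sum of $\im G(B,E+\ti y)$ over all $y\in\{\eta,2\eta,4\eta,\dots\}$ with $y\le y_0$.
\item If $R\le Q+a$, where $Q\ge0$ is a matrix and $a\ge0$ is a number, then for Hermitian $V$,
\[
\theta(B,V,z)^2\le\|Q^{1/2}VQ^{1/2}\|^2+2a\|Q\|\|V\|^2+a^2\|V\|^2.
\]
\end{enumerate}
\end{lm}

\begin{proof}
For (a), note that $R^{1/2}(B-z)R^{1/2}$ is unitary. Part (c) and the operator inequalities in (b) are scalar inequalities applied to the eigenvalues of $B$. The last bound in (b) follows from the resolvent identity, the Cauchy--Schwarz inequality and \eqref{eq:ward}.

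If $R\le TT^*$, then $R^{1/2}=TK$ for a contraction $K$, and so $\theta(B,V,z)\le\|T^*VT\|$. This gives the inequalities for $\theta$ in (b). It also gives (d), with the block row $T=(Q^{1/2},a^{1/2})$.
\end{proof}

\subsection{Products of resolvent chains}
For the rest of the paper, we fix
\[
\delta=10^{-3},\qquad\Gamma=N^{3\delta}.
\]
The next lemma is deterministic. The additional factor $N^{-1}$ in its second bound will pay for the number of shells.

\begin{lm}[Chain estimate]\label{lm:chain}
Fix $k$. Let $\cS$ be a union of at most $k+1$ shells, let $|\cP|\le N^{\delta/2}$, and let $N^{-1/3}\le\lambda\le1$. Let $G^1,\dots,G^\ell$ be matrices, each of which satisfies
\[
|G_{aa}|\le\Gamma,\qquad|G_{ab}|\le\Gamma\lambda\ \ (a\ne b),\qquad\sum_b|G_{ab}|^2\le\frac{\Gamma^2}\lambda,\qquad\sum_b|G_{ba}|^2\le\frac{\Gamma^2}\lambda.
\]
For $1\le t\le\ell$, fix indices $a_t,b_t$ and integers $n_t\ge1$, with $n=\sum n_t\le k$. For a tuple $\bal=(\alpha_{t,j})_{t\le\ell,\,j\le n_t}$ of signed entries of $\cS$, put
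\[
w(\bal)=N^{-n/2}\prod_{t=1}^\ell\bigl|(G^tA_{\alpha_{t,1}}G^t\cdots A_{\alpha_{t,n_t}}G^t)_{a_tb_t}\bigr|.
\]
Then, for large $N$,
\begin{equation}\label{eq:chain1}
\sum_{\bal\ \mathrm{admissible}}w(\bal)\le\lambda^\ell N^{-n/25}.
\end{equation}
If none of the pairs $\{a_t,b_t\}$ is an entry of $\cS$, then also
\begin{equation}\label{eq:chain2}
\sum_{\bal\ \mathrm{admissible,\ not\ simple}}w(\bal)\le\lambda^\ell N^{-1-n/25}.
\end{equation}
\end{lm}

\begin{proof}
We call the $\ell$ factors in $w(\bal)$ \textit{chains}. Together they contain $n+\ell\le2n$ matrix elements of the $G^t$. Each of these will cost at most one factor $\Gamma$, and counting will cost a factor $CN^{\delta n}$. We suppress these factors, whose product is at most $CN^{7\delta n}$. Since $\frac1{18}-7\delta>\frac1{25}$, it suffices to obtain the bounds
\begin{equation}\label{eq:goal}
\lambda^\ell N^{-n/6}\qquad\text{and}\qquad\lambda^\ell N^{-1-(n-2)/6},
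\end{equation}
respectively. For the second one, note that an admissible tuple which is not simple has $n\ge3$, so that $(n-2)/6\ge n/18$. We put $\psi=(N\lambda)^{-1/2}$ and note that
\begin{equation}\label{eq:psi}
\psi\le N^{-1/3},\qquad\psi^2/\lambda\le N^{-1/3}.
\end{equation}

\textit{Step 1. Clusters.} Join two members of $\bal$ if their entries share a row, share a column, or differ by an element of $\cP$. The connected components are called \textit{clusters}. Each cluster is a union of relations. So it has at least two members, and a cluster of size two or three is a single relation. If all clusters have size two, then $\bal$ is simple.

A cluster is \textit{pinned} if one of its rows or columns is among the indices $a_t,b_t$. Otherwise it is \textit{free}. We fix the signs, the partition into clusters, and which clusters are pinned. There are boundedly many such choices.

The set $\cS$ has at most $(k+1)L$ entries in each row and column. Therefore a cluster of size $r$ has at most $N^{\delta r}$ positions once the row or the column of one specified member is given. In particular, a pinned cluster has at most $CN^{\delta r}$ positions. For a free cluster, we use the bounds on the row and column sums and the Cauchy--Schwarz inequality. Summing over its positions, we get
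\begin{equation}\label{eq:sums}
N\psi\quad\text{for one matrix element},\qquad N\psi^2\quad\text{for a product of two},
\end{equation}
provided that each of these elements has one index in the cluster and its other index fixed.

\textit{Step 2. The free clusters.} Suppose that there are $c\geq1$ free clusters with $n_1'=2c+v$ members in total, and that $\ell_1$ chains meet them. Form a multigraph whose vertices are the free clusters and a root. The root represents the pinned clusters and all indices $a_t,b_t$. The edges, called \textit{links}, are the matrix elements whose two indices belong to different vertices. By the definition of clusters, every link is an off-diagonal element.

Each chain is a closed walk starting at the root. Hence the graph is connected, every free cluster has even degree at least $2$, and the root has degree at least $2\ell_1$. So there are at least $c+\ell_1\ge c+1$ links.

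Order the vertices, starting with the root, so that each free cluster is linked to an earlier vertex. Assign each link to its later endpoint. Every free cluster receives at least one link, and some cluster receives at least two. Retain two links for that cluster and one for each of the others. Bound the remaining links, of which there are at least $\ell_1-1$, by $\lambda$. Now drop all constraints between different clusters, and sum over the free clusters in reverse order using \eqref{eq:sums}. Together with their share $N^{-n_1'/2}$ of the prefactor, they contribute at most
\begin{equation}\label{eq:free}
N^{-v/2}\psi^{c+1}\lambda^{\ell_1-1}\le\lambda^{\ell_1}N^{-v/2-c/3}\le\lambda^{\ell_1}N^{-n_1'/6},
\end{equation}
by \eqref{eq:psi}. The last bound also holds if there are no free clusters, with $n_1'=\ell_1=0$.

We claim that for $v\ge1$ the contribution is at most
\begin{equation}\label{eq:free2}
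\lambda^{\ell_1}N^{-1-(n_1'-2)/6}.
\end{equation}
For $v\ge2$, this follows from the middle expression in \eqref{eq:free}.

For $v=1$, one free cluster has size three, and we gain an additional factor $\lambda$. If its degree is at least $4$, there is one more link. If its degree is $2$, its three members are consecutive in one chain. The matrix element between two consecutive members is diagonal only if their signs are opposite and they share a column (when the first sign is $+$) or a row (when it is $-$). If both elements between the three members were diagonal, the cluster would be a corner. By (R3), one of them is off-diagonal. In either case, the contribution is at most
\[
N^{-1/2}\psi^{c+1}\lambda^{\ell_1}\le\lambda^{\ell_1}N^{-5/6-c/3},
\]
which equals \eqref{eq:free2}.

\textit{Step 3. The pinned clusters.} Let $n_0=n-n_1'$ be the number of their members. There are $\ell_0=\ell-\ell_1\le n_0$ chains that meet no free cluster. None of their matrix elements was used in Step 2. The remaining prefactor satisfies
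\begin{equation}\label{eq:pinned}
N^{-n_0/2}\le\lambda^{\ell_0}N^{-n_0/6}.
\end{equation}
Together with \eqref{eq:free}, this gives the first bound in \eqref{eq:goal}.

Now assume that no pair $\{a_t,b_t\}$ is an entry of $\cS$. Then every chain with $n_t=1$ contains an off-diagonal element. At most $\lfloor n_0/2\rfloor$ of the $\ell_0$ chains have $n_t\ge2$. So for $n_0\ge3$ we may replace \eqref{eq:pinned} by
\begin{equation}\label{eq:pinned2}
\lambda^{\ell_0}N^{-n_0/2+\lfloor n_0/2\rfloor/3}\le\lambda^{\ell_0}N^{-1-(n_0-2)/6}.
\end{equation}
A tuple that is not simple has $n_0\ge3$ or $v\ge1$. In the first case we combine \eqref{eq:pinned2} with \eqref{eq:free}, and in the second case \eqref{eq:pinned} with \eqref{eq:free2}. This gives the second bound in \eqref{eq:goal}.
\end{proof}

\section{The comparison to the Gaussian}\label{sec:compare}

\subsection{Observables and weak bounds}
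Let $\ee=1+\sqrt{M/N}$ be the spectral edge. For $N^{-2/3-\delta}\le\eta\le1$, we set
\[
\cE=[\ee-N^{-2/3}\log N,\,N],\qquad\lambda=\max\{\sqrt\eta,\,N^{-1/3}\}.
\]
Let $\Theta(B_{i,j},z)$ be the maximum of $\theta(B_{i,j},W_h,z)$ and $\theta(B_{i,j},\tilde W_h,z)$ over $i\le h\le j$. It is zero for backgrounds of width zero.

\begin{defn}[Weak bounds]
The \textit{weak bounds hold at height $\eta$} if, for each fixed $k$, the following holds with overwhelming probability. For all backgrounds $B$ of width at most $k$ and all $z\in\cE+\ti\eta$,
\begin{equation}\label{eq:weak}
\max_a|G(B,z)_{aa}|\le\Gamma,\qquad\Lambda(B,z)\le\Gamma\lambda,\qquad\Theta(B,z)\le N^{-1/20}.
\end{equation}
\end{defn}

By \eqref{eq:ward} and $\lambda^2/\eta\le\Gamma$, these bounds imply that $G(B,z)$ and $G(B,\bar z)$ satisfy the hypotheses of Lemma \ref{lm:chain}.

\begin{defn}[Observables]
An \textit{observable at height $\eta$} is a function
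\[
O(B)=\int G(B,z)_{ab}\,\mathrm d\nu(z,a,b),
\]
where $\nu$ is a complex measure supported on $z\in\cE\pm\ti\eta$, with total variation at most $N^{1/100}/\lambda$. We require that at most one unordered pair $\{a,b\}$ with $a\ne b$ occurs in the support of $\nu$. If that pair is an entry, we call this entry \textit{exceptional}.
\end{defn}

On Hermitian matrices, the complex conjugate of an observable is again an observable. Moreover, $|O(B)|\le N^2$.

\begin{prop}[Comparison]\label{prop:compare}
Suppose that the weak bounds hold at height $\eta$.
\begin{enumerate}[label=(\roman*)]
\item If an observable satisfies $O(\tilde H)\prec\zeta$ for a deterministic $\zeta$, then $O(B)\prec\zeta+N^{-1/50}$ for all backgrounds $B$ of bounded width.
\item Fix $d$. If observables $O_1,\dots,O_d$ satisfy $\E|O_t(\tilde H)|^{2d}\le C$, then
\[
\E\prod_{t=1}^dO_t(H)=\E\prod_{t=1}^dO_t(\tilde H)+O(N^{-1/100}).
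\]
\end{enumerate}
\end{prop}

For the proof, fix $d$, $D$ and an integer $k\ge30(2d+D+3)$. Choose $\cP$ by Proposition \ref{prop:near} with this $k$ and with $\eps=\delta/2$. Put
\[
F(B)=\prod_{t=1}^dO_t(B),\qquad\Psi=\max_B\ \E\prod_{t=1}^d\bigl(|O_t(B)|+N^{-1/50}\bigr),
\]
where the maximum runs over all backgrounds of width at most $k+1$.

We will use the following observation twice. Let $B=B_{i,j}$ be such a background, and suppose that \eqref{eq:weak} holds. By Lemma \ref{lm:basic}(a), if $V_h\in\{0,W_h,\tilde W_h\}$, then
\begin{equation}\label{eq:holo}
(t_h)\mapsto F\Bigl(B+\sum_{h=i}^jt_hV_h\Bigr)\ \text{ is holomorphic and bounded by }N^{2d}\text{ for }|t_h|\le N^{1/25}.
\end{equation}
All quantities below have moments bounded by powers of $N$. So the event on which \eqref{eq:weak} fails contributes negligibly to their expectations.

\subsection{Adding a fresh perturbation}

\begin{lm}\label{lm:block}
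Let $V$ and $V'$ be fresh perturbations, with the same support, of a background $B$ of width at most $k+1$. Then
\begin{equation}\label{eq:block1}
|\E F(B+V)-\E F(B)|\le CN^{-1/100}\Psi+CN^{-D-2}.
\end{equation}
If the support contains no exceptional entry of $O_1,\dots,O_d$, then
\begin{equation}\label{eq:block2}
|\E F(B+V)-\E F(B+V')|\le CN^{-1-1/100}\Psi+CN^{-D-2}.
\end{equation}
\end{lm}

\begin{proof}
By \eqref{eq:holo} and Cauchy's estimates, $F(B+V)$ agrees with its Taylor polynomial of degree $k$ in $V$ up to $O(N^{-D-2})$. With $G^t=G(B,z_t)$, the Taylor term of degree $n\ge1$ is
\[
(-1)^n\sum_{\emptyset\ne S\subset\{1,\dots,d\}}\ \prod_{t\notin S}O_t(B)\sum_{\substack{n_t\ge1\ (t\in S)\\\sum n_t=n}}\ \int\prod_{t\in S}\bigl(G^t(VG^t)^{n_t}\bigr)_{a_tb_t}\,\mathrm d\nu_t(z_t,a_t,b_t).
\]
Insert $V=N^{-1/2}\sum_\alpha\xi_\alpha A_\alpha$ and take the expectation. There are polynomially many tuples $\bal$. By Lemma \ref{lm:resample}, up to a negligible error we may replace each monomial by $\mu_{\bal}$ and keep only the admissible tuples.

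We now apply \eqref{eq:chain1} with $\ell=|S|\le n$. The term indexed by $S$ is bounded by the expectation of
\[
C\prod_{t\notin S}|O_t(B)|\cdot\bigl(N^{1/100}/\lambda\bigr)^\ell\lambda^\ell N^{-\ell/25}
\le CN^{-1/100}\prod_{t\notin S}|O_t(B)|\cdot N^{-\ell/50}.
\]
Summation over $S$ and $n$ gives \eqref{eq:block1}.

For a simple tuple, $\mu_{\bal}=1$ for both $V$ and $V'$. So the simple tuples cancel in the difference of the two expectations. Using \eqref{eq:chain2} for the other tuples, we obtain \eqref{eq:block2}.
\end{proof}

\subsection{Creating a gap}
Lemma \ref{lm:block} does not directly compare $H^{(j+1)}=B_{j,j}+W_j$ with $H^{(j)}=B_{j,j}+\tilde W_j$. The reason is that $W_j$ is not fresh for $B_{j,j}$, which contains the adjacent shell. We deal with this now.

\begin{proof}[Proof of Proposition \ref{prop:compare}]
Fix $j$ and define
\[
f(B)=F(B+W_j)-F(B+\tilde W_j),\qquad\Delta_hf(B)=f(B+W_h)-f(B).
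\]
Then $f(B_{j,j})=F(H^{(j+1)})-F(H^{(j)})$. Since $B_{i+1,j}=B_{i,j}+W_i$, any function $g$ satisfies $g(B_{i+1,j})=g(B_{i,j})+\Delta_ig(B_{i,j})$. Applying this $k$ times, each time to the last term, yields
\begin{equation}\label{eq:telescope}
f(B_{j,j})=\sum_{r=1}^k\Delta_{j-r+1}\cdots\Delta_{j-1}f(B_{j-r,j})+\Delta_{j-k}\cdots\Delta_{j-1}f(B_{j-k,j}),
\end{equation}
where the product of difference operators is empty for $r=1$.

The last term is the integral over $[0,1]^k$ of a mixed derivative in $k$ variables. By \eqref{eq:holo} and Cauchy's estimates, it is at most $2N^{2d}(N^{1/25}-1)^{-k}\le N^{-D-2}$.

The $r$-th term of the sum is a signed sum, over subsets $T\subset\{j-r+1,\dots,j-1\}$, of
\[
F\Bigl(B_{j-r,j}+\sum_{h\in T}W_h+W_j\Bigr)-F\Bigl(B_{j-r,j}+\sum_{h\in T}W_h+\tilde W_j\Bigr).
\]
Here the shell $j-r$ is missing. So both perturbations are fresh for $B_{j-r,j}$, and they have the same support. For all but at most $d(k+1)$ values of $j$, this support contains no exceptional entry, and we use \eqref{eq:block2}. For the other values, we use \eqref{eq:block1} twice.

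Summing over $j$, we can compare every $H^{(i)}$ with $H^{(0)}=\tilde H$. Moreover, $H^{(i)}$ is obtained from $B_{i,j}$ by adding the fresh perturbation $\sum_{h=i}^j\tilde W_h$, to which \eqref{eq:block1} applies. Hence every background $B$ of width at most $k+1$ satisfies
\begin{equation}\label{eq:master}
|\E F(B)-\E F(\tilde H)|\le CN^{-1/100}\Psi+N^{-D}.
\end{equation}

Take $F=|O|^{2d}$, a product of $2d$ observables, and take $D=d+1$. Let $\mathfrak m$ be the maximum of $\E|O(B)|^{2d}$ over the same backgrounds. Then $\Psi\le C(\mathfrak m+N^{-d/25})$. So the term containing $\mathfrak m$ on the right of \eqref{eq:master} can be absorbed, and
\begin{equation}\label{eq:moments}
\mathfrak m\le2\,\E|O(\tilde H)|^{2d}+N^{-d/25}.
\end{equation}
Since $d$ and $k$ can be taken arbitrarily large, Markov's inequality gives (i). Under the assumption of (ii), the bound \eqref{eq:moments} and H\"older's inequality give $\Psi\le C$. Then (ii) follows from \eqref{eq:master}.
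\end{proof}

\section{Establishing the local bounds}\label{sec:local}

\begin{prop}[Local bounds]\label{prop:local}
For backgrounds $B$ of bounded width, $E\in\cE$ and $N^{-2/3}\le\eta\le1$, we have
\begin{equation}\label{eq:strong}
\Lambda(B,E+\ti\eta)\prec\sqrt\eta,\qquad\Theta(B,E+\ti\eta)\prec N^{-1/12}.
\end{equation}
Moreover, the weak bounds hold at all heights $\eta\in[N^{-2/3-\delta},1]$.
\end{prop}

The bounds \eqref{eq:strong} automatically hold for all $E\in\cE$ simultaneously. Indeed, $\Lambda$ is Lipschitz in $E$ with a polynomial constant, and $\Theta$ changes by at most a factor $2$ when $E$ moves by at most $\eta$.

\begin{proof}
For $\eta=1$, the bounds \eqref{eq:strong} follow from $\|G\|,\|R\|\le1$ and \eqref{eq:shellnorm}. Suppose that they hold on $[\eta_0,1]$ for every fixed width, where $\eta_0\ge N^{-2/3}$. We show that the weak bounds hold on $[\eta_0N^{-\delta},1]$, and that \eqref{eq:strong} extends to the part of this interval above $N^{-2/3}$. A bounded number of such steps proves the proposition.

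\textit{Step 1. The weak bounds.} Applying Lemma \ref{lm:basic}(b) along dyadic heights gives $G_{aa}\prec1$ on $[\eta_0,1]$. So the weak bounds hold there. For $\eta\in[\eta_0N^{-\delta},\eta_0]$, the same lemma with $y=\eta_0$ gives
\[
G_{aa}\prec N^\delta,\qquad\Lambda\prec N^\delta\sqrt{\eta_0}\le N^{3\delta/2}\lambda,\qquad\Theta\prec N^{\delta-1/12}.
\]
These imply \eqref{eq:weak}. From now on, $\eta\ge\max\{\eta_0N^{-\delta},N^{-2/3}\}$, so that $\lambda=\sqrt\eta$.

\textit{Step 2. The bound on $\Lambda$.} The functions $G_{ab}/\lambda$, for $a\ne b$, and $\im G_{aa}/\lambda$ are observables. At $\tilde H$ they are $\prec1$ by Lemma \ref{lm:gauss}(ii). Proposition \ref{prop:compare}(i) gives the first bound in \eqref{eq:strong} on the whole new range.

\textit{Step 3. Fresh shells.} Let $B=B_{i,j}$, and let $V$ be $W_h$ with $i<h\le j$, or $\tilde W_h$ with $i\le h\le j$. Define $Q$ as in Lemma \ref{lm:basic}(c) with $y_0=N^{-1/6}$. Since $Q\ge0$, Step 2 gives
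\[
\max_{a,b}|Q_{ab}|\le\max_aQ_{aa}\prec N^{-1/12}.
\]
Also $\|Q\|\le2/\eta\le2N^{2/3}$.

Fix $d$ and expand $\E(\Tr QVQV)^d$ into monomials of degree $2d$ in the $\xi_\alpha$. Each coefficient is $N^{-d}$ times a product of $2d$ elements of $Q$. By Lemma \ref{lm:resample}, only admissible tuples contribute, up to a negligible error. Such a tuple consists of at most $d$ relations. Each relation is determined by one entry of the shell, by the signs, and by differences in $\cP$. So there are at most $C(NL)^d|\cP|^{2d}$ admissible tuples, where $|\cP|\le N^\eps$ for any prescribed $\eps>0$. It follows that $\E(\Tr QVQV)^d\prec N^{-d/6}$. Therefore
\[
\|Q^{1/2}VQ^{1/2}\|^2\le\Tr QVQV\prec N^{-1/6}.
\]
By Lemma \ref{lm:basic}(c),(d) and \eqref{eq:shellnorm},
\begin{equation}\label{eq:thetafresh}
\theta(B,V,z)^2\prec N^{-1/6}+N^{1/6}N^{2/3}N^{-1}+N^{1/3}N^{-1}\prec N^{-1/6}.
\end{equation}

\textit{Step 4. The adjacent shell.} It remains to bound $\theta(B_{i,j},W_i,z)$. Write $B_{i,j}=B'+W_{i-1}$ with $B'=B_{i-1,j}$. By Step 1, with overwhelming probability $\theta(B',W_{i-1},z)\le\frac12$. On this event, Lemma \ref{lm:basic}(a),(b) gives
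\[
\im G(B_{i,j},E+\ti y)\le2R(B',E+\ti y)\le2R(B',z),\qquad y\ge\eta.
\]
By Lemma \ref{lm:basic}(c) with $y_0=1$, we get $R(B_{i,j},z)\le C(\log N)R(B',z)+1$. The shell $W_i$ is fresh for $B'$, so \eqref{eq:thetafresh} applies to this pair. Lemma \ref{lm:basic}(d) now yields
\[
\theta(B_{i,j},W_i,z)^2\prec\theta(B',W_i,z)^2+N^{2/3}N^{-1}\prec N^{-1/6}.
\]
This completes the induction step.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Let $\cN(E)$ and $\tilde\cN(E)$ be the numbers of eigenvalues of $H$ and $\tilde H$ in $[E,\infty)$. The positive eigenvalues of $H$ are the non-zero numbers $\sigma_i/\sqrt N$.

\subsection{The norm bound and delocalization}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
We may assume that $\eps$ is small. Let $\eta=N^{-2/3}$ and $\kappa_0=N^{-2/3+\eps}$. For $E\in[\ee+\kappa_0,N]$, the function
\[
O(B)=\eta\im\Tr G(B,E+\ti\eta)
\]
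is an observable, since its total variation is at most $2N^{1/3}=2/\lambda$. By Lemma \ref{lm:gauss}(i), with overwhelming probability $\tilde H$ has no eigenvalue above $\ee+\kappa_0/2$. Summing over dyadic $\kappa\ge\kappa_0$, we find
\[
O(\tilde H)\prec\sum_\kappa\frac{\eta^2}{\kappa^2}\,N\kappa^{3/2}\le CN^{-\eps/2}.
\]
By Propositions \ref{prop:local} and \ref{prop:compare}(i), with overwhelming probability $O(H)<\frac12$ for all $E$ in an $\eta$-net of $[\ee+\kappa_0,N]$. An eigenvalue within distance $\eta$ of $E$ would force $O(H)\ge\frac12$. Since $\|H\|\le\sqrt M\le N$, we conclude that $\|H\|\le\ee+\kappa_0$ with overwhelming probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
Let $u$ be a unit eigenvector of $H$ with eigenvalue $E\in\cE$, and let $\eta=N^{-2/3}$. By Proposition \ref{prop:local},
\[
|u(a)|^2\le\eta\im G(H,E+\ti\eta)_{aa}\prec N^{-1}.
\]
A pair of unit singular vectors of $X$, stacked and divided by $\sqrt2$, is such an eigenvector.
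\end{proof}

\subsection{Edge universality}
We first note that
\begin{equation}\label{eq:count}
\cN(\ee-\kappa)\prec N\kappa^{3/2},\qquad\kappa\ge N^{-2/3}.
\end{equation}
This is trivial for $\kappa\ge1$. For $\kappa<1$, put $\kappa'=\max\{\kappa,N^{-2/3+\eps}\}$ with $\eps>0$ small. By Theorem \ref{thm:norm}, with overwhelming probability the left side is at most $2\kappa'\im\Tr G(H,\ee+\ti\kappa')$. Now Proposition \ref{prop:local} applies.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For fixed $s\in\R$, let
\begin{equation}\label{eq:Es}
E_s=\ee+\frac s{2\sqrt N}\bigl(M^{-1/2}+N^{-1/2}\bigr)^{1/3},\qquad\cN_{\mathrm{Ai}}(s)=\#\{i:\mathfrak a_i\ge s\}.
\end{equation}
We have $\sigma_i\ge\sqrt NE_s$ if and only if $\cN(E_s)\ge i$. So it suffices to show that $\cN(E_s)$ converges in distribution to $\cN_{\mathrm{Ai}}(s)$, jointly for finitely many values of $s$.

\textit{Step 1. Smoothing.} Put $\eps=\delta/10$, $\eta=N^{-2/3-\delta}$, $\rho=N^{-2/3-\delta/2}$ and $E_+=\ee+2N^{-2/3+\eps}$. Define
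\[
Z_s(B)=\frac1\pi\int_{E_s}^{E_+}\im\Tr G(B,E+\ti\eta)\,\mathrm dE.
\]
This is an observable at height $\eta$, because its total variation is $O(N^{1/3+\eps})$. It equals $\Tr\varphi(B)$, where $0\le\varphi\le1$ is the Poisson integral of the indicator function of $[E_s,E_+]$.

At points of distance at least $\rho$ from $E_s$ and $E_+$, the function $\varphi$ differs from this indicator function by at most $C\eta/\rho=CN^{-\delta/2}$. For $\kappa\ge N^{-2/3+\eps}$, we also have $\varphi(\ee-\kappa)\le C\eta N^{-2/3+\eps}\kappa^{-2}$. By \eqref{eq:count}, the first error, summed over the eigenvalues above $\ee-N^{-2/3+\eps}$, is $\prec N^{-\delta/2+3\eps/2}$. The second, summed over all other eigenvalues, is $\prec N^{-\delta+\eps/2}$. By Theorem \ref{thm:norm}, with overwhelming probability there is no eigenvalue above $E_+-\rho$. Hence, with overwhelming probability,
\begin{equation}\label{eq:sandwich}
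\cN(E_s+\rho)-N^{-\delta/4}\le Z_s(H)\le\cN(E_s-\rho)+N^{-\delta/4}.
\end{equation}
By Lemma \ref{lm:gauss}(i), the same holds for $\tilde H$ and $\tilde\cN$.

\textit{Step 2. Moments.} Note that $\rho=o(N^{-2/3})$, and that the Airy process almost surely has no point at a given $s$. So \eqref{eq:sandwich} and Lemma \ref{lm:gauss}(iii) show that $Z_s(\tilde H)$ converges to $\cN_{\mathrm{Ai}}(s)$ in distribution, jointly in $s$. Since $0\le Z_s\le2N$, they also show that every moment of $Z_s(\tilde H)$ is bounded. Hence all mixed moments converge.

By Propositions \ref{prop:local} and \ref{prop:compare}(ii), the mixed moments of the variables $Z_s(H)$ have the same limits. The variables $\cN_{\mathrm{Ai}}(s)$ have finite exponential moments, so their joint law is determined by its moments. Thus $Z_s(H)$ converges to $\cN_{\mathrm{Ai}}(s)$ in distribution, jointly in $s$.

\textit{Step 3. Conclusion.} For every fixed $\tau>0$, the bound \eqref{eq:sandwich} gives
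\[
Z_{s+\tau}(H)-N^{-\delta/4}\le\cN(E_s)\le Z_{s-\tau}(H)+N^{-\delta/4}
\]
with overwhelming probability. We let $N\to\infty$ and then $\tau\to0$. This proves the joint convergence of the variables $\cN(E_s)$, and hence the theorem.
\end{proof}

\appendix

\section{On the Gaussian ensemble}\label{app:gauss}

\begin{lm}\label{lm:gauss}
The matrix $\tilde H$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $(\|\tilde H\|-\ee)_+\prec N^{-2/3}$, and $\tilde\cN(\ee-\kappa)\prec N\kappa^{3/2}$ for $\kappa\ge N^{-2/3}$.
\item $\Lambda(\tilde H,E+\ti\eta)\prec\sqrt\eta$ for $E\in\cE$ and $N^{-2/3}\le\eta\le1$.
\item In the notation \eqref{eq:Es}, $\tilde\cN(E_s)$ converges in distribution to $\cN_{\mathrm{Ai}}(s)$, jointly for finitely many $s$. For each $s$, the expectations $\E\exp\tilde\cN(E_s)$ are bounded in $N$, and $\E\exp\cN_{\mathrm{Ai}}(s)<\infty$.
\end{enumerate}
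\end{lm}

\begin{proof}
Part (i) follows from the rigidity of the eigenvalues of sample covariance matrices \cite[Theorem 2.10]{BEKYY}.

For (ii), a dyadic decomposition and (i) give $\im\Tr G\prec N\sqrt\eta$. The law of $\tilde H$ is invariant under conjugation by $U(M)\times U(N)$. So $G_{aa}$ has the law of $\langle v,Gv\rangle$, where $v$ is an independent uniform unit vector in the block that contains $a$. The squared overlap of $v$ with each eigenvector is $\prec N^{-1}$. Hence $\im G_{aa}\prec N^{-1}\im\Tr G\prec\sqrt\eta$.

For $b\ne a$, we use the invariance under those unitaries that fix the $a$-th basis vector. Consider the coordinates of the $a$-th column of $G$ that lie in the block of $b$, omitting the coordinate $a$. They form a rotation invariant vector whose dimension is of order $N$. By \eqref{eq:ward},
\[
|G_{ba}|^2\prec\frac{\im G_{aa}}{N\eta}\prec\frac1{N\sqrt\eta}\le\eta.
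\]

The convergence in (iii) is the soft edge limit of the Laguerre unitary ensemble \cite{Fo,Jo,So2}. This ensemble is determinantal with a Hermitian kernel, so $\tilde\cN(E_s)$ is distributed as a sum of independent Bernoulli variables \cite[Theorem 7]{HKPV}. Any such sum $S$ satisfies
\[
\E\exp S\le\exp(2\,\E S)\le\P(S=0)^{-2}.
\]
Here $\P(S=0)\to F_2(s)>0$. The last assertion follows from Fatou's lemma.
\end{proof}

\end{document}
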